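\documentclass[10pt,a4paper]{amsart}
\usepackage[left=2.8cm,right=2.8cm,top=2.2cm,bottom=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{mythm}{Theorem}[section]
\newtheorem{mylem}[mythm]{Lemma}
\newtheorem{myprop}[mythm]{Proposition}
\newtheorem{mycor}[mythm]{Corollary}
\theoremstyle{definition}
\newtheorem{mydefn}[mythm]{Definition}
\theoremstyle{remark}
\newtheorem{myrem}[mythm]{Remark}
\newtheorem{mypara}[mythm]{}
\numberwithin{equation}{mythm}

\newcommand{\bb}{\mathbb}
\newcommand{\ca}{\mathcal}
\newcommand{\scr}{\mathscr}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\Omega}}
\newcommand{\df}{\mathrm{d}}
\newcommand{\gal}{\mathrm{Gal}}
\newcommand{\ho}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Rep}{\mathbf{Rep}}
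\newcommand{\Hig}{\mathbf{Higgs}}

\title{The Semilinear Galois Representations of $p$-adic Valuation Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the semilinear representations of the Galois group of any $p$-adic valuation field of height $1$ over its completed algebraic closure, in terms of Higgs modules over explicit division algebras, and we compute their cohomology. No discreteness, finiteness or smallness is assumed. We also determine the valuation rings with separably closed residue field over which Tate's theorem on homomorphisms of $p$-divisible groups holds. Both results rest on He's computation of Galois cohomology and on a dichotomy for $\bb{Z}_p$-extensions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\begin{mypara}
Let $F$ be a complete valuation field of height $1$ over $\bb{Q}_p$, $G_F$ its absolute Galois group, and $C$ its completed algebraic closure. For a discrete valuation, the groups $H^q(F,C(n))=H^q(G_F,C(n))$ were determined by Tate \cite{tate} and Hyodo \cite{hyodo86}. Most points of a rigid analytic space have a non-discrete residue field, and He \cite{he} recently treated two classes of such fields. He calls $F$ \emph{arithmetic} if the torsion of $\Omega^1_{\OO_F/\bb{Z}_p}$ is bounded, and \emph{geometric} if the differents in the cyclotomic tower of $F$ are bounded. We write $\hO^q_F=\hO^q_{\OO_F/\bb{Z}_p}[1/p]$.
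\end{mypara}

\begin{mythm}[{\cite[1.4]{he}}]\label{thm:intro-he}
If $F$ is arithmetic, then $H^q(F,C(n))$ is $\hO^n_F$ for $n\geq0$ and $q\in\{n,n+1\}$, and is zero otherwise. If $F$ is geometric, then $H^q(F,C(n))=\hO^q_F(n-q)$.
\end{mythm}

\begin{mypara}
He presents this theorem as a first step towards $p$-adic Hodge theory, abelian and non-abelian, over general valuation fields. The basic non-abelian problem is to describe the category $\Rep(F)$ of finite-dimensional continuous semilinear $C$-representations of $G_F$.

For a discrete valuation with perfect residue field, this was done by Sen \cite{sen} and Fontaine \cite[\S2]{fontaine}, who found that the simple objects can have non-commutative endomorphism rings. Brinon \cite{brinon} constructed Sen operators for imperfect residue fields with a finite $p$-basis. On smooth rigid spaces, the corresponding theory is the $p$-adic Simpson correspondence of Faltings \cite{faltings}, Abbes-Gros-Tsuji \cite{agt} and Heuer \cite{heuer25}, which Bhatt-Zhang express through a gerbe on the cotangent bundle (see \cite[\S4]{bhatt}). For non-discrete fields, the closest earlier work is that of Qu-Yu \cite{quyu}. Assuming that $F$ contains a complete algebraically closed field and that $\hO^1_F$ is finite-dimensional, they construct Sen operators and relate the small representations to prismatic crystals.

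In this article we describe all of $\Rep(F)$ for every $F$. Put $\Delta=\bb{Z}$ if $F$ is arithmetic and $\Delta=0$ otherwise, and consider the algebra
\begin{align}\label{eq:algebra}
\scr{A}^\bullet_F=\bigoplus_{n\in\Delta}H^\bullet(F,C(n)),
\end{align}
where we call $n$ the weight. A \emph{nilpotent Higgs module} over $F$ is a finite-dimensional $\Delta$-graded $F$-vector space $M$ with an element $\theta\in\End_F(M)\otimes_F\scr{A}^1_F$ of total weight $0$, whose coefficients in a basis of $\scr{A}^1_F$ are commuting nilpotent endomorphisms. For an $F$-algebra $D$, let $\Hig(F,D)$ be the category of nilpotent Higgs modules with a right action of $D$. We put $\overline{H}=H^1(F,C)\otimes_F\overline{F}$. It contains the class of $\log\chi$, where $\chi$ is the cyclotomic character. Each $a\in\overline{H}$ has a field of definition $F(a)$, finite over $F$. Let $D_a$ be the central division algebra over $F(a)$ whose class is the image of $a$ under the connecting map
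\begin{align}\label{eq:beta}
\beta:H^1(F(a),C)\longrightarrow H^2(F(a),\mu_{p^\infty})\subseteq\Br(F(a))
\end{align}
of the logarithm sequence $0\to\mu_{p^\infty}\to1+\mathfrak{m}_C\to C\to0$. The following is our main result.
\end{mypara}

\begin{mythm}[{see \ref{thm:main} and \ref{cor:simple}}]\label{thm:intro-main}
Let $F$ be any complete valuation field of height $1$ over $\bb{Q}_p$.
\begin{enumerate}
\item There is an $F$-linear equivalence
\begin{align}
\Rep(F)\simeq\bigoplus_a\Hig(F(a),D_a),
\end{align}
where $a$ runs through representatives of the $G_F$-orbits in $\overline{H}/\bb{Z}\log\chi$.
\item If $(M,\theta)$ is the component of $W\in\Rep(F)$ at $a=0$, then $H^\bullet(F,W)$ is the cohomology of the weight $0$ part of the Higgs complex $(M\otimes_F\scr{A}_F^\bullet,\theta)$.
\item The simple objects of $\Rep(F)$ correspond bijectively to the $G_F$-orbits in $\overline{H}$. The one attached to $a$ has endomorphism ring $D_a$ and dimension $[F(a):F]\cdot\deg D_a$.
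\end{enumerate}
\end{mythm}

\begin{mypara}
The algebras $D_a$ are computed by cyclic symbols (see \ref{prop:symbol}). They cannot be omitted: their degrees are unbounded as soon as $\mu_{p^\infty}\subseteq F$ and $\dim\hO^1_F\geq2$. The algebra $\scr{A}^\bullet_F$ is always given by \ref{thm:intro-he}, because of the next statement. It was known for certain fields of transcendence degree at most $1$ (\cite[5.22, 5.29]{he}).
\end{mypara}

\begin{myprop}[{see \ref{thm:dichotomy}}]\label{prop:intro-dichotomy}
Every $F$ is either arithmetic or geometric. In the second case, $F\overline{\bb{Q}}_p/F$ is almost \'etale.
\end{myprop}

\begin{mypara}
Tate used his computation to prove that a $p$-divisible group over a discrete valuation ring of mixed characteristic is determined by its Tate module \cite[Theorem 4]{tate}. This fails over $\OO_C$, where Scholze-Weinstein \cite{sw} showed that one must remember the Hodge-Tate filtration. We locate the boundary between the two behaviours. It does not coincide with the boundary between arithmetic and geometric fields (see \ref{rem:example}).
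\end{mypara}

\begin{mythm}[{see \ref{thm:tate}}]\label{thm:intro-tate}
Assume that the residue field of $F$ is separably closed. The Tate module functor from $p$-divisible groups over $\OO_F$ to representations of $G_F$ is fully faithful if and only if there is no unit $x\in B_{\mathrm{dR}}^+/t^2$ with $g(x)=\chi(g)x$ for all $g\in G_F$.
\end{mythm}

\begin{mypara}
We outline the proofs. For \ref{prop:intro-dichotomy}, we show that in a $\bb{Z}_p$-extension any wild ramification, however small, grows until the normalized traces are bounded. The inequality behind this is modelled on one of Hyodo \cite{hyodo87} for discrete valuations.

For \ref{thm:intro-main}, the main point is that every representation becomes a successive extension of lines over a finite extension of $F$. Over a geometric field, we obtain this by successive approximation, as Faltings \cite{faltings} does for small representations. We work on $G_F$ itself and use only He's integral bounds, which are uniform in $F$ thanks to \ref{prop:intro-dichotomy}. This is why $\hO^1_F$ may have any dimension. The arithmetic case follows by Sen's method. The lines are classified by a logarithm, as in \cite{heuer22}, and the Brauer classes measure the failure of their descent, as in \cite{fontaine} and \cite{bhatt}.

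The equivalence in \ref{thm:intro-main} depends on choices of cocycles, although the decomposition into blocks does not. We prove nothing here about de Rham or crystalline representations, and we do not determine the essential image in \ref{thm:intro-tate}.
\end{mypara}

\begin{mypara}
Section \ref{sec:notation} lists the results that we take from \cite{he}. Section \ref{sec:ram} treats $\bb{Z}_p$-extensions. We triangulate representations in Section \ref{sec:triang}, identify the block of the unit object in Section \ref{sec:higgs}, and complete the classification in Section \ref{sec:final}. Section \ref{sec:pdiv} concerns $p$-divisible groups.
\end{mypara}

\section{Notation and Conventions}\label{sec:notation}

\begin{mypara}
We keep the notation $F$, $C$, $G_F$, $\chi$, $\Delta$, $\scr{A}^\bullet_F$, $\overline{H}$ of the introduction. The Henselian case reduces to the complete one, since completion changes neither $G_F$ nor $C$. We put $F_n=F(\mu_{p^n})$, $F_\infty=\bigcup_nF_n$ and $L=\widehat{F_\infty}$. Matrices and continuous cochains carry the sup norm, and linear maps carry the operator norm.
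\end{mypara}

\begin{mypara}
Cohomology always means continuous group cohomology. For a closed subgroup $N\subseteq G_F$, the field $C^N$ is the completion of $\overline{F}^N$ (Ax-Sen-Tate \cite{ax}). For $F'/F$ finite and $W\in\Rep(F)$, the representation induced from $W|_{G_{F'}}$ is $W\otimes_FF'$. Hence Shapiro's lemma gives
\begin{align}\label{eq:base-change}
H^q(F,W)\otimes_FF'=H^q(F',W).
\end{align}
In particular, $\overline{H}$ is the union of the $H^1(F',C)$.
\end{mypara}

\begin{mythm}[{\cite{he}}]\label{thm:he}
\leavevmode
\begin{enumerate}
\item {\rm(5.10, 5.11, 5.13, 5.17)} Discretely valued fields are arithmetic, fields containing a perfectoid field are geometric, and no field is both. Each notion is unchanged by finite extensions. The torsion of $\hO^1_{\OO_F/\bb{Z}_p}$ is bounded.\label{he:basic}
\item {\rm(5.13, 5.14)} If $F$ is not arithmetic, then $C(1)\cong C$, the twist $\OO_F\{1\}=T_p(\Omega^1_{\OO_F/\bb{Z}_p})$ is free of rank $1$, and $\Lambda_F=\hO^1_{\OO_F/\bb{Z}_p}\{-1\}$ is torsion-free.\label{he:twist}
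\item {\rm(8.3, 9.5, 9.6)} If $F$ is geometric, there is a canonical linear map $h:\Lambda_F\to H^1(F,\OO_C)$, which up to twist and sign sends $\df\log u$ to the Kummer class of $u\in\OO_F^\times$. The maps
\begin{align}\label{eq:he}
h:\wedge^q\Lambda_F/p^r\longrightarrow H^q(F,\OO_C/p^r)
\end{align}
given by cup product have kernel and cokernel killed by a power of $p$ that depends only on $q$ and on the norm of the different of $F_\infty/F$. They induce $(\wedge^q\Lambda_F)^\wedge[1/p]\cong H^q(F,C)$.\label{he:geo}
\item {\rm(9.18)} If $F$ is arithmetic, cup products identify $\scr{A}^\bullet_F$ with $\hO_F^\bullet\otimes_F\wedge^\bullet(F\log\chi)$, where $\hO^q_F$ has weight $q$ and $\log\chi$ has weight $0$.\label{he:ari}
\item {\rm(9.8, 9.10--9.12)} If $F$ is arithmetic, then $\hO^q_L=(\OO_L\otimes_{\OO_F}\Omega^q_{\OO_F/\bb{Z}_p})^\wedge[1/p]$. Moreover, there is $A>1$ with the following property for all large $m$. The group $\gal(F_\infty/F_m)$ is isomorphic to $\bb{Z}_p$, say with generator $\gamma_m$; the normalized trace extends to a projection $\ca{T}_m:L\to F_m$ of norm $\leq A$; and $\gamma_m-1$ has an inverse of norm $\leq A$ on $\ker\ca{T}_m$.\label{he:trace}
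\end{enumerate}
\end{mythm}

\begin{mypara}\label{para:adapted}
Let $\Lambda$ be a $p$-adically complete torsion-free $\OO_F$-module. We give $\Lambda[1/p]$ the norm $\|x\|=\inf\{|\pi|\ :\ x\in\pi\Lambda\}$. Fix real numbers $0<t_i<1$ with $\prod_it_i\geq1/2$. We call a finite or infinite sequence $e_1,e_2,\ldots\in\Lambda$ \emph{adapted} if $\|e_i\|\geq|p|$ and the distance from $e_i$ to the span of $e_1,\dots,e_{i-1}$ is at least $t_i\|e_i\|$. Since finite-dimensional subspaces are closed, a finite adapted sequence can be extended to an adapted basis of any finite-dimensional subspace containing it.

By induction, $\|\sum a_ie_i\|\geq|p^2|\max|a_i|$ for an adapted sequence. More generally, for a finite sum over increasing multi-indices,
\begin{align}\label{eq:adapted}
\sum a_Ie_{i_1}\wedge\dots\wedge e_{i_q}\in\pi\cdot\wedge^q\Lambda\quad\Longrightarrow\quad|a_I|\leq|p^{-2q}\pi|\ \text{ for all }I.
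\end{align}
Indeed, let $\Lambda_0$ be the intersection of $\Lambda$ with the span of the $e_i$ that occur. As $\Lambda/\Lambda_0$ is torsion-free, $\Lambda$ is a filtered union of direct sums of $\Lambda_0$ with finite free modules. Thus we may replace $\Lambda$ by $\Lambda_0$, which lies in $p^{-2}\bigoplus\OO_Fe_i$.
\end{mypara}

\section{Ramification of $\bb{Z}_p$-Extensions}\label{sec:ram}
We show that the traces in a $\bb{Z}_p$-extension have only two possible behaviours (see \ref{prop:zp}). It follows that every valuation field is arithmetic or geometric (see \ref{thm:dichotomy}).

\begin{mypara}\label{para:almost-etale}
Let $E$ be a non-discrete Henselian valuation field of height $1$ over $\bb{Q}_p$. We call an algebraic extension of $E$ \emph{almost \'etale} if $\|\Tr_{E'/E}\|=1$ for every finite subextension $E'$. Equivalently, $E'$ has elements of trace $1$ with norm arbitrarily close to $1$. The different of $E'/E$ then has norm $1$ (\cite[4.5]{he}). By multiplying such elements and taking their partial traces, one sees that the notion is stable under towers and unions, and, for Galois extensions, under base change. By approximation, it is unchanged by completing $E$. Every algebraic extension of a field with perfectoid completion is almost \'etale (\cite[6.6.2, 6.6.6]{gr}).

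We put $\varrho=|\zeta_p-1|$, so that $\varrho^{p-1}=|p|$. For a cyclic extension $E'/E$ of degree $p$ with generator $\sigma$, we put $s(E'/E)=\|\sigma-1\|\leq1$.
\end{mypara}

\begin{mylem}\label{lem:trace}
If $\mu_p\subseteq E$ and $s=s(E'/E)$, then $s\geq\varrho$ and $\|\Tr_{E'/E}\|=s^{p-1}$.
\end{mylem}
\begin{proof}
A Kummer generator shows that $s\geq\varrho$. We have $\Tr_{E'/E}=P(\sigma)$, where
\begin{align}\label{eq:P}
P(X)=1+X+\dots+X^{p-1}=\sum_{j=0}^{p-1}\binom{p}{j+1}(X-1)^j.
\end{align}
Hence $\|\Tr_{E'/E}\|\leq\max(|p|,s^{p-1})=s^{p-1}$. Conversely, if $x\in E'\setminus E$ has minimal polynomial $Q$, then $x^{p-1}/Q'(x)$ has trace $1$ and norm $(|x|/|\sigma x-x|)^{p-1}$.
\end{proof}

\begin{mylem}[{cf. \cite[\S4]{hyodo87}}]\label{lem:hyodo}
Assume that $\mu_p\subseteq E$. Let $E''/E$ be cyclic of degree $p^2$ with intermediate field $E'$, and put $s=s(E'/E)$, $s'=s(E''/E')$. Then
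\begin{align}
s'\leq\max\big(s^{p-1+1/p},\ (|p|s)^{1/p}\big).
\end{align}
\end{mylem}
\begin{proof}
This is clear if $s=1$ or $s'=\varrho$, so we assume that $s<1$ and $s'>\varrho$. Fix a real number $r$ with $\varrho/s'<r<1$. Let $\sigma$ generate $\gal(E''/E)$, put $\tau=\sigma^p$, and take $\xi\in E''^\times$ with $\tau\xi=\zeta_p\xi$.

By \eqref{eq:P}, we have $\|P(\zeta_p\tau)-P(\tau)\|\leq\varrho s'^{p-2}$. By \ref{lem:trace}, there is $x\in E''$ with $P(\tau)x=1$ and $\varrho s'^{p-2}|x|\leq r$. Then $a=\Tr_{E''/E'}(\xi x)=\xi\cdot P(\zeta_p\tau)x$ satisfies $|a/\xi-1|\leq r$. After replacing $\xi$ by $\xi/a$, we have $|\xi-1|\leq r$. Since $r\geq\varrho$, the element $z=\xi^p\in E'$ satisfies $|z-1|\leq r^p$.

Put $w=\sigma(\xi)/\xi-1$. It lies in $E'$, we have $|w|<1$, and
\begin{align}\label{eq:w}
|(1+w)^p-1|=|\sigma z-z|\leq sr^p,\qquad N_{E'/E}(1+w)=\tau(\xi)/\xi=\zeta_p.
\end{align}
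Expanding the norm, we see that $N_{E'/E}(1+w)-1-N_{E'/E}(w)$ is a sum of traces of nonempty products of conjugates of $w$. Therefore $\varrho\leq\max(s^{p-1}|w|,|w|^p)$. In particular $|w|>\varrho$, so that $|w|^p\leq sr^p$ by \eqref{eq:w}. We obtain $\varrho\leq\max(s^{p-1+1/p}r,\ sr^p)$, and we let $r$ tend to $\varrho/s'$.
\end{proof}

\begin{myprop}\label{prop:zp}
A $\bb{Z}_p$-extension $\bigcup_nE_n$ of $E$ is almost \'etale, or else the normalized traces $p^{-n}\Tr_{E_n/E}$ are uniformly bounded.
\end{myprop}
\begin{proof}
We may adjoin $\mu_p$: the first alternative descends by averaging over a group of order prime to $p$, and the second by restriction. Write $s(E_{n+1}/E_n)=\varrho^{u_n}$ with $0\leq u_n\leq1$. If all $u_n$ vanish, the extension is almost \'etale by \ref{lem:trace}. Otherwise, \ref{lem:hyodo} gives
\begin{align}
u_{n+1}\geq\phi(u_n),\qquad\phi(u)=\min\Big(\big(p-1+\tfrac1p\big)u,\ \frac{p-1+u}{p}\Big).
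\end{align}
The function $\phi$ is continuous and increasing, with $\phi(u)>u$ for $0<u<1$ and $\phi(1)=1$. Hence $u_n\to1$, and then $1-u_{n+1}\leq(1-u_n)/p$ for large $n$. By \ref{lem:trace}, the norm of $p^{-n}\Tr_{E_n/E}$ is at most $|p|^{-\sum_i(1-u_i)}<\infty$.
\end{proof}

\begin{mycor}\label{cor:zp}
Assume that $F$ is non-discrete. Let $\ell:G_F\to\bb{Z}_p$ be a continuous homomorphism whose class in $H^1(F,C)$ is zero. Then the extension of $F$ cut out by $\ell$ is almost \'etale.
\end{mycor}
\begin{proof}
We may assume that $\ell(\gamma)=1$ for some $\gamma$. Write $\ell(g)=gy-y$. Then $y$ lies in the completion of the extension. If the normalized traces were bounded, they would extend to an invariant projection $\ca{T}$ from this completion onto $F$, and we would have $1=\ca{T}(\gamma y-y)=0$.
\end{proof}

\begin{mypara}\label{para:line}
Let $\ca{L}\in\Rep(F)$ be a line, given in some basis by a cocycle $\rho:G_F\to C^\times$. On an open subgroup, $\rho$ takes values in $1+p^2\OO_C$, and $\log\rho$ defines a class $a(\ca{L})\in\overline{H}$. It does not depend on the basis, since $C^\times=\overline{F}^\times(1+p^2\OO_C)$. It is therefore $G_F$-invariant and lies in $H^1(F,C)$. It is additive for tensor products, and $a(C(1))=\log\chi$.

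If $a(\ca{L})=0$, then $\ca{L}\cong C$. Indeed, $\log\rho(g)=gy-y$ on an open subgroup. After shrinking the subgroup and subtracting an element of $\overline{F}$ from $y$, we have $y\in p^2\OO_C$. Then $\exp(-y)$ gives a vector fixed by an open subgroup, and we apply \eqref{eq:base-change}.
\end{mypara}

\begin{mythm}\label{thm:dichotomy}
If $F$ is not arithmetic, then $F\overline{\bb{Q}}_p/F$ is almost \'etale. In particular, $F$ is geometric, and the bound in {\rm\ref{thm:he}.(\ref{he:geo})} can be taken independent of $F$.
\end{mythm}
\begin{proof}
By \ref{thm:he}, $F$ is non-discrete and $C(1)\cong C$. Thus the class of $\log\chi$ is zero. Let $K$ be the cyclotomic $\bb{Z}_p$-extension of $\bb{Q}_p$. Then $FK/F$ is almost \'etale by \ref{cor:zp}. As $\widehat{K}$ is perfectoid, so is $F\overline{\bb{Q}}_p/FK$. Hence the different of $F_\infty/F$ has norm $1$.
\end{proof}

\section{Triangulation of Representations and Cohomology of Lines}\label{sec:triang}
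The purpose of this section is to prove the following theorem. We treat geometric fields first and then descend along the cyclotomic tower.

\begin{mythm}\label{thm:triang}
\leavevmode
\begin{enumerate}
\item Every $W\in\Rep(F)$ has a complete flag stable under an open subgroup of $G_F$.\label{triang:flag}
\item If $\ca{L}\in\Rep(F)$ is a line with $a(\ca{L})\notin\bb{Z}\log\chi$, then $H^q(F,\ca{L})=0$ for all $q$.\label{triang:vanish}
\end{enumerate}
\end{mythm}

\subsection{The geometric case}

\begin{mypara}
Assume that $F$ is geometric, so that the class of $\log\chi$ is zero. We put $\Lambda=\Lambda_F$. Let $(\ca{C}^\bullet,\delta)$ be the complex of continuous cochains of $G_F$ with values in $C$. The symbol $O(\eta)$ denotes a term of norm at most a constant times $\eta$. \emph{All such constants depend only on $p$ and on the cohomological degree.}

We say that $z\in\ca{C}^q$ \emph{represents $\omega\in\wedge^q\Lambda[1/p]$ at scale $R$} if $\omega=\pi\omega_0$ and $z=\pi z_0$, where $|\pi|\leq R$, $\omega_0\in\wedge^q\Lambda$, and $z_0$ is a cocycle in the class $h(\omega_0)\in H^q(F,\OO_C)$. This is compatible with sums and products. As $\wedge^q\Lambda$ is torsion-free, two representatives of $\omega$ at scale $R$ differ by $\delta w$ with $\|w\|\leq R$.
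\end{mypara}

\begin{mylem}\label{lem:estimate}
Let $R,\eta>0$ and $z\in\ca{C}^q$.
\begin{enumerate}
\item If $\|z\|\leq R$ and $\|\delta z\|\leq\eta$, then $z=z_1+\delta w+O(\eta)$, where $z_1$ represents some $\omega$ at scale $O(R)$ and $w=O(R)$.\label{est:1}
\item If $z$ represents $\omega$ at scale $R$, and $\|z-\delta w\|\leq\eta$ with $\|w\|\leq R$, then $\omega\in\pi\cdot\wedge^q\Lambda$ with $\pi=O(\eta)$.\label{est:2}
\end{enumerate}
\end{mylem}
\begin{proof}
After rescaling, we may take $R=1$ and $\eta=|p^r|$ with $r\geq0$. The two statements are then the bounds for the cokernel and the kernel of \eqref{eq:he}. These bounds are uniform by \ref{thm:dichotomy}.
\end{proof}

\begin{mypara}
Let $(e_i)$ be an adapted sequence in $\Lambda$ (\ref{para:adapted}), and let $z_i$ be a cocycle in the class $h(e_i)$. For a sequence $\theta=(\theta_i)$ in $\mathrm{M}_d(F)$ tending to $0$, we put
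\begin{align}
Z_\theta(g)=\sum_iz_i(g)\theta_i,\qquad\|\theta\|=\max_i\|\theta_i\|,\qquad\kappa(\theta)=\max_{i,j}\|[\theta_i,\theta_j]\|.
\end{align}
\end{mypara}

\begin{myprop}\label{prop:small}
There is $\varepsilon_0>0$, depending only on $p$, with the following property. Let $0<\varepsilon\leq\varepsilon_0$, and let $\rho:G_F\to\mathrm{GL}_d(C)$ be a continuous cocycle with $\|\rho-1\|\leq\varepsilon^2$. Then $\rho$ is cohomologous to $\exp(Z_\theta)$, for some adapted sequence and some $\theta$ with $\|\theta\|\leq\varepsilon$ and $\kappa(\theta)=0$.
\end{myprop}
\begin{proof}
Suppose that $\rho=\exp(Z_\theta)+b$, where the adapted sequence is finite, $\|\theta\|\leq\varepsilon$ and $\|b\|\leq\eta\leq\varepsilon^2$. This holds at the start with the empty sequence and $\eta=\varepsilon^2$. We show how to halve $\eta$.

Put $X=Z_\theta(g)$ and $Y=gZ_\theta(g')$, so that $X+Y=Z_\theta(gg')$, and write $\kappa=\kappa(\theta)$. In the free algebra on $X$ and $Y$, the part of degree $n$ of $\exp(X)\exp(Y)-\exp(X+Y)$, multiplied by $n!$, has integer coefficients and lies in the ideal generated by $[X,Y]$. Hence, for $\varepsilon\leq|p^2|$,
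\begin{align}
\exp(X)\exp(Y)-\exp(X+Y)=\tfrac12[X,Y]+O(\varepsilon\kappa).
\end{align}
With $R=\max(\eta,\kappa)$, the cocycle identity $\rho(gg')=\rho(g)\cdot g\rho(g')$ becomes
\begin{align}\label{eq:mc}
\sum_{i,j}(z_i\cup z_j)[\theta_i,\theta_j]+2\delta b=O(\varepsilon R).
\end{align}
Entry by entry, the sum represents $2\sum_{i<j}[\theta_i,\theta_j]e_i\wedge e_j$ at scale $R$. By \ref{lem:estimate}.(\ref{est:2}) and \eqref{eq:adapted}, we get $\kappa=O(\varepsilon R)$. For $\varepsilon$ small this forces $R=\eta$. Thus $\kappa=O(\varepsilon\eta)$, and $\delta b=O(\varepsilon\eta)$ by \eqref{eq:mc}.

We apply \ref{lem:estimate}.(\ref{est:1}) to the entries of $b$, and extend the adapted sequence so that its span contains the finitely many forms that appear. By \eqref{eq:adapted}, we obtain
\begin{align}
b=Z_{\theta'}+\delta w+O(\varepsilon\eta),\qquad\theta'=O(\eta),\qquad w\in\mathrm{M}_d(C),\quad w=O(\eta).
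\end{align}
Consequently,
\begin{align}
(1-w)^{-1}\rho(g)\,g(1-w)=\exp(Z_{\theta+\theta'}(g))+O(\varepsilon\eta).
\end{align}
If $\varepsilon_0$ is small enough, then $\|\theta+\theta'\|\leq\varepsilon$ and the new error is at most $\eta/2$. We iterate. The corrections $\theta'$ and $w$ tend to $0$, so the sequences $\theta$ and the changes of basis converge. In the limit $b=0$ and $\kappa=0$.
\end{proof}

\begin{myprop}\label{prop:geo}
Theorem {\rm\ref{thm:triang}} holds for geometric fields.
\end{myprop}
\begin{proof}
(\ref{triang:flag}) Since $\varepsilon_0$ does not depend on the field, \ref{prop:small} applies to $W$ over a finite extension of $F$. Over a further finite extension, the commuting matrices $\theta_i$ are simultaneously triangular.

(\ref{triang:vanish}) We fix $q$. By \eqref{eq:base-change}, we may replace $F$ by a finite extension. By \ref{prop:small}, we may then assume that $\ca{L}$ is given by $1+\alpha=\exp(Z_\theta)$, where $\theta_i\in F$ and $\tau=\|\theta\|$ is as small as we wish. We have $\tau\neq0$ since $\ca{L}$ is nontrivial. Let $a=\sum\theta_ie_i$ and $Z=\sum\theta_iz_i$ be the finite sums over the $i$ with $|\theta_i|>\tau^2$. Then $\alpha=Z+O(\tau^2)$ and $\|a\|\geq|p^2|\tau$.

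The cohomology of $\ca{L}$ is that of $\ca{C}^\bullet$ with the differential $Dz=\delta z+\alpha\cup z$. Take $z\in\ca{C}^q$ with $Dz=0$ and $\|z\|\leq1$. As $\delta z=O(\tau)$, \ref{lem:estimate}.(\ref{est:1}) gives
\begin{align}\label{eq:z}
z=z_1+Dw+z_2,\qquad w=O(1),\quad z_2=O(\tau),
\end{align}
where $z_1$ represents some $\omega$ at scale $O(1)$. Applying $D$, we find $Z\cup z_1+\delta z_2=O(\tau^2)$. Hence $a\wedge\omega\in\pi\cdot\wedge^{q+1}\Lambda$ with $\pi=O(\tau^2)$, by \ref{lem:estimate}.(\ref{est:2}).

The bounds on $\omega$ and $a\wedge\omega$ already hold in the exterior algebra of a finite free submodule of $\Lambda$ containing $a$. There, $a=\pi_0f$ with $f$ a member of a basis and $|\pi_0|\geq\|a\|$. If $\iota$ denotes contraction with the dual basis vector, then
\begin{align}
\omega=a\wedge\nu+\omega',\qquad\nu=\pi_0^{-1}\iota(\omega),\quad\omega'=\pi_0^{-1}\iota(a\wedge\omega).
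\end{align}
We represent $\nu$ by a cocycle $y$ at scale $O(\tau^{-1})$, and $\omega'$ at scale $O(\tau)$. Then $z_1=Z\cup y+\delta w'+O(\tau)$ with $w'=O(1)$. By \eqref{eq:z},
\begin{align}
z=D(w+y+w')+O(\tau),\qquad w+y+w'=O(\tau^{-1}).
\end{align}
For $\tau$ small, the error is a $D$-cocycle of norm at most $|p|$. Repeating the argument and summing the resulting series, we see that $z$ is a $D$-coboundary. For $q=0$ the cochains $w,y,w'$ are zero, and the conclusion is that $z=0$.
\end{proof}

\subsection{The arithmetic case}

\begin{mylem}\label{lem:ari}
Assume that $F$ is arithmetic. Let $\alpha\in F$ and $j\in\bb{N}$ with $\alpha\neq j$. For large $m$, let $C(\alpha)$ be the twist of $C$ by the character $\chi^\alpha=\exp(\alpha\log\chi)$ of $G_{F_m}$. Then $\gamma_m-1$ is bijective on $H^j(L,C(\alpha))$ for large $m$.
\end{mylem}
\begin{proof}
The field $L$ is geometric. By \ref{thm:he}.(\ref{he:geo}, \ref{he:trace}), the group in question is $(\OO_L\otimes\Omega^j_{\OO_F/\bb{Z}_p})^\wedge[1/p]$, and $\gamma_m$ acts by $\lambda^{-1}\gamma_m\otimes1$ with $\lambda=\chi(\gamma_m)^{j-\alpha}$. For large $m$ we have $0<|\lambda-1|<1/A$. Then $\gamma_m-\lambda$ has a bounded $F$-linear inverse on $L=F_m\oplus\ker\ca{T}_m$, and this inverse extends to the completed tensor product.
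\end{proof}

\begin{myprop}\label{prop:ari}
Theorem {\rm\ref{thm:triang}} holds for arithmetic fields.
\end{myprop}
\begin{proof}
(\ref{triang:flag}) By induction, it suffices to find a line in $W\neq0$ stable under an open subgroup. Every finite extension of $L$ comes from one of $F$. So by \ref{prop:geo}, we may assume that $W$ has a complete flag stable under $G_L$. The classes of its graded lines form a finite subset of $H^1(L,C)$, which is stable under $\gal(F_\infty/F)$ by the Jordan-H\"older theorem. These classes are fixed by $\gamma_m$ for large $m$, so they vanish by \ref{lem:ari}. Hence $V=W^{G_L}$ is nonzero (\ref{para:line}). It is a finite-dimensional $L$-vector space, as $C\otimes_LV\to W$ is injective.

We now follow Sen \cite{sen}. Let $U$ be the matrix of $\gamma_m$ in a basis of $V$, with $m$ so large that $\varepsilon=\|U-1\|<A^{-4}$. Put $U_2=U-\ca{T}_m(U)$, and write $U_2=(1-\gamma_m)B$ with $\|B\|\leq A\|U_2\|\leq A^2\varepsilon$. After the change of basis $1+B$, the matrix of $\gamma_m$ is
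\begin{align}
(1+B)^{-1}U\gamma_m(1+B)=\ca{T}_m(U)+U',\qquad\|U'\|\leq A^3\varepsilon\|U_2\|.
\end{align}
Thus the new component in $\ker\ca{T}_m$ has norm at most $A^4\varepsilon\|U_2\|$. If we start with $\varepsilon$ smaller still, all successive matrices stay within $A\varepsilon<A^{-4}$ of $1$, and the process converges to a basis in which $U$ has entries in $F_m$. In this basis, $G_{F_m}$ acts through limits of powers of $U$. An eigenvector of $U$ over a finite extension $F'$ of $F_m$ spans a line of $W$ stable under $G_{F'}$.

(\ref{triang:vanish}) We have $a(\ca{L})=\alpha\log\chi$ with $\alpha\in F\setminus\bb{Z}$, so that $\ca{L}\cong C(\alpha)$ over $F_m$ for large $m$ (\ref{para:line}). The complex $\mathrm{R}\Gamma(F_m,C(\alpha))$ is the fibre of $\gamma_m-1$ on $\mathrm{R}\Gamma(L,C(\alpha))$: this holds for the discrete modules $\OO_C(\alpha)/p^r$, and we take the derived limit and invert $p$. By \ref{lem:ari}, $H^q(F_m,\ca{L})=0$ for large $m$. We conclude by \eqref{eq:base-change}.
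\end{proof}

By \ref{thm:dichotomy}, Propositions \ref{prop:geo} and \ref{prop:ari} prove \ref{thm:triang}.

\section{Nilpotent Higgs Modules and the Principal Block}\label{sec:higgs}
We identify the successive extensions of Tate twists with nilpotent Higgs modules (see \ref{thm:principal}). A flatness property reduces the comparison of cohomology to finitely many directions in $\scr{A}^1_F$.

\begin{mylem}\label{lem:flat}
For every finite-dimensional subspace $V\subseteq\scr{A}^1_F$, the algebra $\scr{A}^\bullet_F$ is flat over $\wedge^\bullet V$, and $\wedge^\bullet V\to\scr{A}_F^\bullet$ is injective.
\end{mylem}
\begin{proof}
By \ref{thm:he} and \ref{thm:dichotomy}, we have $\scr{A}^q_F=(\wedge^q\Lambda)^\wedge[1/p]$ for a complete torsion-free module $\Lambda$. Namely, $\Lambda=\Lambda_F$ in the geometric case, and in the arithmetic case $\Lambda$ is the sum of $\OO_F\log\chi$ and the torsion-free quotient of $\hO^1_{\OO_F/\bb{Z}_p}$.

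Consider an adapted sequence $(e_i)$ that begins with a basis of $V$. By \eqref{eq:adapted}, the closure in each degree of the subalgebra that it generates consists of the uniquely written series $\sum a_Ie_{i_1}\wedge\dots\wedge e_{i_q}$ with $a_I\to0$. This closed subalgebra is free over $\wedge^\bullet V$. Any countable subset of $\scr{A}^\bullet_F$ lies in such a subalgebra, so $\scr{A}^\bullet_F$ is their filtered union.
\end{proof}

\begin{mypara}
Let $\Rep_0(F)$ be the full subcategory of successive extensions of the $C(n)$, $n\in\Delta$. We put $\Hig(F)=\Hig(F,F)$. We choose a basis $(e_i)$ of the vector space $\scr{A}^1_F$ with $e_i$ of weight $n_i$, and cocycles $z_i:G_F\to C(n_i)$ representing the $e_i$. For a nilpotent Higgs module $(M,\theta=\sum\theta_i\otimes e_i)$, we put
\begin{align}
\Phi(M)=\bigoplus_{n\in\Delta}M_n\otimes_FC(-n),\qquad g\cdot x=\exp\Big(\sum_i\theta_i\otimes z_i(g)\Big)\big((1\otimes g)x\big).
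\end{align}
The sum and the exponential series are finite. The formula defines an action because the $\theta_i$ commute. We obtain an exact $F$-linear tensor functor $\Phi:\Hig(F)\to\Rep_0(F)$.
\end{mypara}

\begin{mythm}\label{thm:principal}
The functor $\Phi$ is an equivalence, and there is a natural isomorphism
\begin{align}\label{eq:principal}
H^\bullet(M\otimes_F\scr{A}^\bullet_F,\theta)\stackrel{\sim}{\longrightarrow}\bigoplus_{n\in\Delta}H^\bullet(F,\Phi(M)(n))
\end{align}
that preserves weights.
\end{mythm}
\begin{proof}
Let $V$ be the span of finitely many $e_i$. The nilpotent Higgs modules with $\theta\in\End(M)\otimes V$ form the category $\ca{N}_V$ of finite-dimensional graded modules over $\mathrm{Sym}(V^\vee)$ supported at the origin. By the Artin-Rees lemma, its Yoneda groups agree with those computed among all graded modules. Summing over all shifts of the grading and using the Koszul resolution, we get
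\begin{align}
\Ext^\bullet_{\ca{N}_V}(F,M)=H^\bullet(M\otimes\wedge^\bullet V,\theta),\qquad\Ext^\bullet_{\ca{N}_V}(F,F)=\wedge^\bullet V.
\end{align}

Exact sequences in $\Rep(F)$ split topologically, so they have connecting maps. Applying $\Phi$ to a Yoneda extension $x$ and composing the connecting maps, we get a map $\partial_x$ from $\scr{A}^\bullet_F$ to the target of \eqref{eq:principal}. For $x\in\Ext^1_{\ca{N}_V}(F,F)=V$, the definition of $\Phi$ shows that $\partial_x$ is the cup product with $x$. With the usual signs, $x\otimes b\mapsto\partial_x(b)$ therefore defines a map
\begin{align}
H^\bullet(M\otimes\wedge^\bullet V,\theta)\otimes_{\wedge^\bullet V}\scr{A}^\bullet_F\longrightarrow\bigoplus_{n\in\Delta}H^\bullet(F,\Phi(M)(n)).
\end{align}
By \ref{lem:flat}, its source is $H^\bullet(M\otimes\scr{A}^\bullet_F,\theta)$. The map is compatible with long exact sequences and with enlarging $V$. It is the identity when $\dim M=1$. Since $\theta$ is nilpotent, it is an isomorphism for all $M$ by the five lemma.

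We apply this to $\ho_F(M,M')$ in weight $0$. In degrees $0$ and $1$, the source of \eqref{eq:principal} is the group of morphisms, respectively of extensions, in $\Hig(F)$; for extensions we use that $\wedge^2\scr{A}^1_F\to\scr{A}^2_F$ is injective. Thus $\Phi$ is fully faithful and bijective on $\Ext^1$. Its essential image contains the $C(n)$ and is stable under extensions, so it is $\Rep_0(F)$.
\end{proof}

\section{Brauer Classes and Final Classification}\label{sec:final}
We decompose $\Rep(F)$ into blocks and move each block to the principal one by a Morita equivalence (see \ref{thm:main}). We then compute the division algebras that occur (see \ref{prop:symbol}).

\begin{mydefn}
The \emph{spectrum} of $W\in\Rep(F)$ is the set of classes $a(\ca{L})\in\overline{H}$ of the graded lines of a flag as in \ref{thm:triang}.(\ref{triang:flag}). For $a\in H^1(F,C)$, we let $\Rep_a(F)$ be the full subcategory of representations with spectrum in $a+\bb{Z}\log\chi$.
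\end{mydefn}

By the Jordan-H\"older theorem, the spectrum is independent of the flag and stable under $G_F$. For $a=0$, the notation agrees with that of Section \ref{sec:higgs}. Indeed, if $W\neq0$ has spectrum in $\bb{Z}\log\chi$, then some $W(n)$ has a nonzero vector fixed by an open subgroup (\ref{para:line}), and hence one fixed by $G_F$ \eqref{eq:base-change}.

\begin{mylem}\label{lem:blocks}
Induction defines an equivalence $\bigoplus_a\Rep_a(F(a))\simeq\Rep(F)$, where $a$ runs through representatives of the $G_F$-orbits in $\overline{H}/\bb{Z}\log\chi$.
\end{mylem}
\begin{proof}
Let $F'/F$ be a finite Galois extension over which $W$ has a stable flag. By \ref{thm:triang}.(\ref{triang:vanish}), two lines with distinct classes modulo $\bb{Z}\log\chi$ have no nonzero morphisms or extensions. Hence there is a unique and functorial $G_{F'}$-stable decomposition $W=\bigoplus_xW_x$, where $W_x$ has spectrum in the coset $x\in\overline{H}/\bb{Z}\log\chi$. By uniqueness, $gW_x=W_{gx}$ for $g\in G_F$. It remains to note that the stabilizer of $x=a+\bb{Z}\log\chi$ is $G_{F(a)}$: if $ga=a+n\log\chi$, then $n\log\chi=0$ because the orbit of $a$ is finite.
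\end{proof}

\begin{myprop}\label{prop:morita}
For $a\in H^1(F,C)$, there is an $F$-linear equivalence $\Rep_a(F)\simeq\Hig(F,D_a)$.
\end{myprop}
\begin{proof}
The logarithm $1+\mathfrak{m}_C\to C$ has a continuous section. Choose a continuous map $c:G_F\to1+\mathfrak{m}_C$ with $c(1)=1$, whose logarithm is a cocycle representing $a$. Then
\begin{align}\label{eq:u}
u(g,g')=c(g)\cdot g(c(g'))\cdot c(gg')^{-1}
\end{align}
is a continuous cocycle with values in the discrete group $\mu_{p^\infty}$, and it represents $\beta(a)$. It is inflated from a finite Galois extension $F'/F$ containing its values.

Let $B=\bigoplus_{g\in\gal(F'/F)}F'b_g$ be the crossed product with $b_gx=g(x)b_g$ and $b_gb_{g'}=u(g,g')^{-1}b_{gg'}$. It is central simple over $F$, and $B^{\mathrm{op}}$ is Morita equivalent to $D_a$. By \eqref{eq:u}, the formula
\begin{align}
g\cdot(x\otimes b)=c(g)g(x)\otimes b_gb
\end{align}
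makes $S=C\otimes_{F'}B$ an object of $\Rep(F)$ with a right action of $B$. Over $F'$, it is a direct sum of copies of a line of class $a$. The equivariant map $B^{\mathrm{op}}\otimes_FC\to\End_C(S)$ is an isomorphism, as its source is simple and both sides have the same dimension.

By Morita theory, $W\mapsto\ho_C(S,W)$ is an equivalence from $\Rep(F)$ to the category of left $B$-modules in $\Rep(F)$, with quasi-inverse $S\otimes_{B\otimes C}(-)$. It translates spectra by $-a$. Hence it identifies $\Rep_a(F)$ with the left $B$-modules in $\Rep_0(F)$. By \ref{thm:principal}, these are the left $B$-modules in $\Hig(F)$, or equivalently the right $D_a$-modules.
\end{proof}

\begin{mythm}\label{thm:main}
There is an $F$-linear equivalence $\Rep(F)\simeq\bigoplus_a\Hig(F(a),D_a)$, with $a$ as in {\rm\ref{lem:blocks}}. If $(M,\theta)$ is the component of $W$ at $a=0$, then $H^q(F,W)$ is the weight $0$ part of $H^q(M\otimes_F\scr{A}^\bullet_F,\theta)$.
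\end{mythm}
\begin{proof}
The equivalence is given by \ref{lem:blocks} and \ref{prop:morita}. The other components of $W$ have no cohomology, by \ref{thm:triang} and \eqref{eq:base-change}. The second statement is therefore \eqref{eq:principal}.
\end{proof}

\begin{mycor}\label{cor:simple}
The spectrum defines a bijection from the isomorphism classes of simple objects of $\Rep(F)$ to the $G_F$-orbits in $\overline{H}$. The simple object attached to $a$ has endomorphism ring $D_a$ and dimension $[F(a):F]\cdot\deg D_a$.
\end{mycor}
\begin{proof}
The simple objects of $\Hig(F(a),D_a)$ are $D_a$ placed in one weight $n\in\Delta$, with $\theta=0$. Under \ref{prop:morita}, this object corresponds to a representation of dimension $\deg D_a$ with spectrum $\{a-n\log\chi\}$. It remains to induce from $F(a)$ to $F$.
\end{proof}

\begin{myprop}\label{prop:symbol}
\leavevmode
\begin{enumerate}
\item Let $\ell:G_F\to\bb{Z}_p$ be a continuous homomorphism, and let $\alpha\in F$ with $p^n\alpha\in p^2\OO_F$. Then $\beta(\alpha\ell)$ is the cup product of the Kummer class of $\exp(p^n\alpha)$ in $H^1(F,\mu_{p^n})$ with $\ell\bmod p^n$.\label{symbol:1}
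\item If $\mu_{p^\infty}\subseteq F$ and $\dim_F\hO^1_F\geq2$, then $\deg D_a$ is unbounded for $a\in H^1(F,C)$.\label{symbol:2}
\end{enumerate}
\end{myprop}
\begin{proof}
(\ref{symbol:1}) Let $v$ be a $p^n$-th root of $\exp(p^n\alpha)$. In \eqref{eq:u} we may take $c(g)=v^{\ell(g)}$, which gives $u(g,g')=(g(v)/v)^{\ell(g')}$.

(\ref{symbol:2}) The differentials of units span a dense subspace of $\hO^1_F$. By \ref{lem:flat}, there are units $u_1,u_2$ such that $\omega=\df u_2\wedge\df\log u_1$ is nonzero in $\hO^2_F$. Let $\ell$ be the Kummer character of $u_1$, and put $a_n=p^{2-n}u_2\ell$. By (\ref{symbol:1}), $\beta(a_n)$ is the symbol of $\exp(p^2u_2)$ and $u_1$ modulo $p^n$. If $p^k$ kills this symbol, then $p^{k+2}\omega$ lies, up to twist, in the kernel of \eqref{eq:he} for $r=n$. Thus $n-k$ is bounded above independently of $n$. Finally, the order of $\beta(a_n)$ divides $\deg D_{a_n}$.
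\end{proof}

\begin{myrem}
Formula \ref{prop:symbol}.(\ref{symbol:1}) determines $\beta$ when $F$ is arithmetic, since then $H^1(F,C)=F\log\chi$. It also determines $\beta$ when $\mu_{p^\infty}\subseteq F$: the Kummer characters span a dense subspace, and $\beta$ vanishes near $0$ because small cocycles can be exponentiated.
\end{myrem}

\section{Homomorphisms of $p$-Divisible Groups}\label{sec:pdiv}
We prove the criterion for Tate's theorem (see \ref{thm:tate}). The counterexamples are constructed over an algebraically closed subfield of $C$, and \ref{cor:zp} allows us to descend them to $\OO_F$.

\begin{mypara}\label{para:sw}
We recall the following from \cite[Theorem B and \S5.1]{sw}. The functor $\ca{G}\mapsto(T,W)$, where $T=T_p\ca{G}$ and $W=\Lie\,\ca{G}\otimes C\subseteq T\otimes C(-1)$, is an equivalence from $p$-divisible groups over $\OO_C$ to pairs of a finite free $\bb{Z}_p$-module and a subspace. The quotient by $W$ is $\omega_{\ca{G}^\vee}\otimes C(-1)$. The rational Dieudonn\'e module of $\ca{G}$ is isomorphic to $D\otimes B^+_{\mathrm{cris}}$ for an isocrystal $D=\bigoplus_\lambda D_\lambda$ over $\overline{\bb{F}}_p$. It defines a vector bundle $\scr{E}(\ca{G})$ on the Fargues-Fontaine curve, which is the modification of $T\otimes\OO$ along $W$. Thus the completed stalk $\Xi(\ca{G})$ of $\scr{E}(\ca{G})$ at infinity satisfies
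\begin{align}\label{eq:xi}
T\otimes B^+_{\mathrm{dR}}\subseteq\Xi(\ca{G})\subseteq t^{-1}T\otimes B^+_{\mathrm{dR}},\qquad\Xi(\ca{G})/(T\otimes B^+_{\mathrm{dR}})=W.
\end{align}

By \cite[\S8.2]{ff}, $\ho(\OO(\lambda),\OO(\mu))$ and $\Ext^1(\OO(\mu),\OO(\lambda))$ vanish for $\lambda>\mu$, and the endomorphisms of $\OO(\lambda)$ are those of the corresponding isocrystal. Hence a morphism of rational Dieudonn\'e modules is block triangular for the slope decomposition, with constant diagonal blocks. By specialization to the residue field, \emph{these diagonal blocks are the maps induced on the slope parts of the special fibres}.

We put $B_2=B^+_{\mathrm{dR}}/t^2$, and we call a unit $x\in B_2$ a \emph{period} if $gx=\chi(g)x$ for all $g\in G_F$.
\end{mypara}

\begin{mylem}\label{lem:period}
Let $x$ be a period with image $y\in C^\times$. Then $F$ is geometric, $y\in L$, and $\df y=0$ in $\hO^1_L$. Moreover, let $C_0\subseteq C$ be the completed algebraic closure of $\bb{Q}_p(y)$. Then $G_F$ acts on $C_0$ through the Galois group of an almost \'etale extension of $F$.
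\end{mylem}
\begin{proof}
As $H^0(F,C(-1))\neq0$, the field $F$ is not arithmetic. So $F$ is geometric and $F_\infty/F$ is almost \'etale, by \ref{thm:dichotomy}. The element $x$ is fixed by $G_L$, so $y\in L$. After multiplying $x$ by a power of $p$, we may assume that $|y|<1$.

Suppose that a nonzero $v\in\OO_L$ has a lift $\widetilde{v}\in B_2$ fixed by $G_L$. Let $v^\flat$ be a system of $p$-power roots of $v$. Then $[v^\flat]/\widetilde{v}-1$ lies in $tB_2=C(1)$, and its coboundary is the Kummer cocycle of $v$. So the Kummer class of $v$ vanishes in $H^1(L,C(1))$. For $v=1+y$, this gives $\df y=0$ by \ref{thm:he}.(\ref{he:geo}). For $v=y$, it shows that $L(y^{1/p^\infty})/L$ is almost \'etale, by \ref{cor:zp}.

The closure $P$ of $\bb{Q}_p(\mu_{p^\infty},y^{1/p^\infty})$ is a completed residue field of a perfectoid disc, and hence is perfectoid (\cite[6.7]{scholze}). By \ref{para:almost-etale}, $L\overline{P}/L$ is almost \'etale. Finally, $C_0$ is the completion of $\overline{P}$, and it is stable under $G_F$ because $\bb{Q}_p(y)$ is.
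\end{proof}

\begin{mylem}[{cf. \cite[\S3.2]{tate}, \cite{sen}}]\label{lem:descent}
Let $E$ be the completion of an almost \'etale Galois extension of $F$ with group $\Sigma$. Every continuous cocycle $U:\Sigma\to1+\mathrm{M}_d(\mathfrak{m}_E)$ is a coboundary.
\end{mylem}
\begin{proof}
By compactness, $\eta=\|U-1\|<1$, and we may assume that $\eta>0$. Choose an open normal subgroup $\Sigma'$ on which $\|U-1\|\leq\eta^2$, and $b\in E^{\Sigma'}$ of trace $1$ with $|b|\leq\eta^{-1/2}$. Put $V=\sum_gU(g)g(b)$, summed over representatives of $\Sigma/\Sigma'$. Then $\|V-1\|\leq\eta^{1/2}$ and $\|V^{-1}U(g)g(V)-1\|\leq\eta^{3/2}$ for all $g$. We iterate and pass to the limit.
\end{proof}

\begin{mythm}\label{thm:tate}
Consider the map $\ho_{\OO_F}(\ca{G},\ca{H})\to\ho_{G_F}(T_p\ca{G},T_p\ca{H})$, for $p$-divisible groups $\ca{G},\ca{H}$ over $\OO_F$.
\begin{enumerate}
\item If $F$ is arithmetic, it is always bijective.\label{tate:1}
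\item If the residue field of $F$ is separably closed, it is bijective for all $\ca{G},\ca{H}$ if and only if there is no period.\label{tate:2}
\end{enumerate}
\end{mythm}
\begin{proof}
Injectivity follows from flatness. An equivariant map $f:T_p\ca{G}\to T_p\ca{H}$ is given by matrices over $F$ on the Hopf algebras of the $p^n$-torsion. So it extends over $\OO_F$ if and only if it extends over $\OO_C$, that is, if and only if it preserves the subspaces $W$.

(\ref{tate:1}) The obstruction is an equivariant map $\Lie\,\ca{G}\otimes C\to\omega_{\ca{H}^\vee}\otimes C(-1)$. It vanishes since $H^0(F,C(-1))=0$.

(\ref{tate:2}) \emph{Suppose that $f$ does not extend.} Put $N=\ho(\Xi(\ca{G}),\Xi(\ca{H}))/t^2$. By \eqref{eq:xi}, $tf$ defines an element of $N$ outside $tN$, on which $G_F$ acts by $\chi$.

The group $G_F$ acts trivially on the residue field of $C$, and therefore on the special fibres of $\ca{G}$ and $\ca{H}$ over it. By \ref{para:sw}, its action on $D\otimes B^+_{\mathrm{cris}}$ differs from the action on the second factor by block triangular maps with identity diagonal blocks. Hence $N$ has a stable filtration by direct summands whose graded pieces have invariant bases. On the other hand, $N/tN$ has an invariant basis, because the Dieudonn\'e crystals of $\ca{G}$ and $\ca{H}$ can be evaluated on $\OO_F$. Consequently, the filtration of $N/tN$ splits equivariantly. Combining these two facts, we get a basis $f_1,\dots,f_n$ of $N$ such that
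\begin{align}
(g-1)f_j\in\sum_{i<j}tB_2f_i\qquad\text{for all }g\in G_F.
\end{align}
Write $tf=\sum x_if_i$, and let $j$ be the largest index for which $x_j$ is a unit. Since $t^2=0$, the coefficient of $f_j$ in $g(tf)$ is $g(x_j)$. Thus $x_j$ is a period.

\emph{Conversely, suppose that there is a period.} Let $y$ and $C_0$ be as in \ref{lem:period}. Choose $p$-divisible groups $\ca{G}_1,\ca{G}_2$ over $\bb{Z}_p$ of height $3$ and dimensions $2$ and $1$, with isoclinic special fibres. Let $(T_i,W_i)$ be their pairs over $C_0$. Then $W_2\cong C_0$ and $(T_1\otimes C_0(-1))/W_1\cong C_0(-1)$. The element $y$ gives a $G_F$-equivariant isomorphism $\psi$ from the first line to the second. We put
\begin{align}
T=T_1\oplus T_2,\qquad W=\{(w_1,w_2)\in(T_1\otimes C_0(-1))\oplus W_2\ :\ w_1\bmod W_1=\psi(w_2)\}.
\end{align}
This pair defines a $p$-divisible group $\ca{G}_0$ over $\OO_{C_0}$ with a semilinear action of $G_F$, and equivariant maps $\ca{G}_1\to\ca{G}_0\to\ca{G}_2$.

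The sequence $0\to\scr{E}(\ca{G}_1)\to\scr{E}(\ca{G}_0)\to\scr{E}(\ca{G}_2)\to0$ is exact. It splits, since its outer terms are $\OO(2/3)$ and $\OO(1/3)$. By \ref{para:sw}, the two maps identify the slope parts of the special fibre of $\ca{G}_0$, up to isogeny, with the special fibres of $\ca{G}_1$ and $\ca{G}_2$. Hence $G_F$ acts trivially on the special fibre of $\ca{G}_0$.

Let $E$ be the completion of the almost \'etale extension cut out by the action on $C_0$. It contains $C_0$. The Hopf algebra of $\ca{G}_0[p^n]$ over $\OO_E$ is a lattice in the space of maps $T/p^n\to E$. So the Galois action on it is continuous, and we have seen that it is trivial modulo $\mathfrak{m}_E$. By \ref{lem:descent}, it has an invariant basis. Taking invariants for all $n$, we obtain a $p$-divisible group over $\OO_F$ with Tate module $T$, whose base change to $\OO_E$ is that of $\ca{G}_0$. The equivariant inclusion $T_2\to T$ does not send $W_2$ into $W$, so it does not extend.
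\end{proof}

\begin{myrem}\label{rem:example}
There are geometric fields with residue field $\overline{\bb{F}}_p$ that have no period, so that Tate's theorem holds over them. Put $K=W(\overline{\bb{F}}_p)[1/p](\mu_{p^2})$, and let $\gamma$ generate $\Gamma=\gal(K_\infty/K)\cong\bb{Z}_p$. For $m\geq1$, take variables $Y_{m,j}$ with $0\leq j<p^m$. We let $\Gamma$ act on their $\bb{Z}_p$-span by identifying $Y_{m,j}$ with $(\gamma-1)^j\in\bb{Z}_p[\Gamma/\Gamma^{p^m}]$. We give $K_\infty(Y)$ a monomial valuation with
\begin{align}
1>|Y_{m,0}|>|Y_{m,1}|>\dots>|Y_{m,p^m-1}|>|p|^{1/2},
\end{align}
where all the $|Y_{m,j}|$ and $|p|$ are multiplicatively independent. Then $\Gamma$ acts isometrically and with open stabilizers. Let $F$ be the completion of $K_\infty(Y)^\Gamma$. Its residue field is $\overline{\bb{F}}_p$, and $L$ is the completion of $K_\infty(Y)$. The Laurent monomials form an orthogonal basis of $L$ over $\widehat{K_\infty}$.

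The trace of $Y_{m,0}$ from the $m$-th layer to $F$ has norm $|Y_{m,p^m-1}|>|p|^{1/2}$. So the normalized traces are unbounded, and $F$ is geometric by \ref{prop:zp}. Suppose that there is a period, with image $y\in L$. By \ref{lem:period}, $y$ is killed by all the bounded derivations $Y_{m,j}\partial/\partial Y_{m,j}$. Hence $y\in\widehat{K_\infty}$ and $\gamma y=\chi(\gamma)y$, which contradicts \ref{thm:intro-he} for $K$.
\end{myrem}

\begin{thebibliography}{AGT16}
\bibitem[AGT16]{agt} A. Abbes, M. Gros and T. Tsuji, \emph{The $p$-adic Simpson correspondence}, Ann. of Math. Stud. 193, Princeton Univ. Press, 2016.
\bibitem[Ax70]{ax} J. Ax, \emph{Zeros of polynomials over local fields---the Galois action}, J. Algebra 15 (1970), 417--428.
\bibitem[Bha26]{bhatt} B. Bhatt, \emph{Non-abelian $p$-adic Hodge theory and stacks}, arXiv:2611.13877.
\bibitem[Bri03]{brinon} O. Brinon, \emph{Une g\'en\'eralisation de la th\'eorie de Sen}, Math. Ann. 327 (2003), 793--813.
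\bibitem[Fal05]{faltings} G. Faltings, \emph{A $p$-adic Simpson correspondence}, Adv. Math. 198 (2005), 847--862.
\bibitem[FF18]{ff} L. Fargues and J.-M. Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque 406 (2018).
\bibitem[Fon04]{fontaine} J.-M. Fontaine, \emph{Arithm\'etique des repr\'esentations galoisiennes $p$-adiques}, Ast\'erisque 295 (2004), 1--115.
\bibitem[GR03]{gr} O. Gabber and L. Ramero, \emph{Almost ring theory}, Lecture Notes in Math. 1800, Springer, 2003.
\bibitem[He25]{he} T. He, \emph{The $p$-adic Galois cohomology of valuation fields}, arXiv:2502.14858.
\bibitem[Heu22]{heuer22} B. Heuer, \emph{Line bundles on rigid spaces in the $v$-topology}, Forum Math. Sigma 10 (2022), e82.
\bibitem[Heu25]{heuer25} B. Heuer, \emph{A $p$-adic Simpson correspondence for smooth proper rigid varieties}, Invent. Math. 240 (2025); arXiv:2307.01303.
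\bibitem[Hyo86]{hyodo86} O. Hyodo, \emph{On the Hodge-Tate decomposition in the imperfect residue field case}, J. Reine Angew. Math. 365 (1986), 97--113.
\bibitem[Hyo87]{hyodo87} O. Hyodo, \emph{Wild ramification in the imperfect residue field case}, Adv. Stud. Pure Math. 12 (1987), 287--314.
\bibitem[QY25]{quyu} X. Qu and J. Yu, \emph{Rational Hodge--Tate prismatic crystals of quasi-l.c.i algebras and non-abelian $p$-adic Hodge theory}, arXiv:2511.03458.
\bibitem[Sch12]{scholze} P. Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES 116 (2012), 245--313.
\bibitem[Sen80]{sen} S. Sen, \emph{Continuous cohomology and $p$-adic Galois representations}, Invent. Math. 62 (1980), 89--116.
\bibitem[SW13]{sw} P. Scholze and J. Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. 1 (2013), 145--237.
\bibitem[Tat67]{tate} J. Tate, \emph{$p$-divisible groups}, Proc. Conf. Local Fields (Driebergen, 1966), Springer, 1967, 158--183.
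\end{thebibliography}

\end{document}
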